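# The critical level and the exact minimax risk for spectral norm estimation of sparse correlation matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a high-dimensional elliptical model we determine the minimax risk, including its constant, for estimating a correlation matrix with rows in a weak $\ell_q$-ball under the squared spectral norm. To our knowledge only the rate was known, even for Gaussian observations. When dimension and effective sparsity grow polynomially in $n$, the risk is asymptotically $(1-q)^{-2}c^2(\lambda_n^2/n)^{1-q}$. Here $c$ is the radius of the ball, and the critical level $\lambda_n$ is given by an extremal problem for subharmonic functions in the plane. It satisfies $\frac4\pi a_n\le\lambda_n^2<2a_n$ for an explicit logarithm $a_n$, and both constants are best possible. A single estimator attains this risk without knowledge of the ball and without moment assumptions. Threshold estimators based on Pearson's correlation or Kendall's tau miss it at every threshold level.

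## 1. Introduction

Suppose that we observe $n$ independent copies $X_1,\dots,X_n$ of a $p$-dimensional random vector and wish to estimate its correlation matrix $\rho$. For large $p$ this requires structural assumptions. A standard one is that every row of $\rho$ lies in a weak $\ell_q$-ball of radius $c$, where $0\le q<1$. The usual estimator thresholds a pilot estimate entry by entry (Bickel and Levina, 2008; El Karoui, 2008). Cai and Zhou (2012) proved that it attains the minimax rate $c^2(\log p/n)^{1-q}$ under the squared spectral norm.

A rate does not say where the threshold should be placed, or whether one should threshold at all. Jurczak (2014) took up the first question for Kendall's tau in elliptical models. For Gaussian data and the level $\alpha(\log p/n)^{1/2}$, he showed that the critical constant for rate optimality is $2\sqrt2/3$ under the Frobenius norm and lies in $[2\sqrt2/3,4/3]$ under the spectral norm. Behind this work lie two questions that concern all estimators. How weak may correlations be and still be of use? And what is the smallest attainable risk? For sparse normal means the answers are classical, and thresholding is asymptotically minimax (Donoho and Johnstone, 1994).

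We answer both questions for the spectral norm. Allow an additional bound $\Lambda\in[2,\infty]$ on the largest eigenvalue of $\rho$, and put
$$
k=cn^{q/2},\qquad m=\min(\Lambda,1+c),\qquad a_n=\log\frac{pm}{k^2},\qquad b_n=\log\frac km. \tag{1.1}
$$
Let $T(a,b)$ be the infimum of all $t\ge0$ for which there is a subharmonic function $u$ on $\mathbb C$ with
$$
u\le0\ \text{ on }\mathbb R,\qquad u(1)=0,\qquad u(x+iy)\le ty^2+\min(tx^2-a,\,b). \tag{1.2}
$$
Under polynomial growth conditions we prove that the minimax risk is asymptotically equal to
$$
R_n=\frac{c^2}{(1-q)^2}\Big(\frac{\lambda_n^2}{n}\Big)^{1-q},\qquad \lambda_n^2=T(a_n,b_n). \tag{1.3}
$$
The lower bound holds for Gaussian data. The upper bound is attained by one estimator, simultaneously for all elliptical distributions and all these sparsity classes. Hence neither heavy tails nor adaptation affect the constant.

The number $\lambda_n/\sqrt n$ is the critical level of the problem. Below it, the common sign of the correlations in a row can be concealed by a negligible number of further entries. Above it, correlations can be recovered in the aggregate, although thresholding at this level would admit far too much noise. The optimal estimator applies a smooth function to every entry of a pilot. This function is chosen so that the result is an almost unbiased estimate of a smoothly thresholded version of $\rho$.

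### 1.1. Relation to other literature

The closest results are those of Cai and Zhou (2012) and Jurczak (2014). Cai and Liu (2011) studied which constants make entry-dependent thresholds rate optimal. Goes, Lerman and Nadler (2020) attained the Gaussian rate for elliptical data by thresholding Tyler's estimator. These papers determine the risk up to constant factors. Cai and Wu (2020) and Chen, Qiu and Zhang (2023) treat related detection problems.

Our lower bound keeps the bipartite form and the row-by-row argument of Cai and Zhou. This links the problem to estimating the sum of a sparse vector, for which Collier, Comminges and Tsybakov (2017) found the rate $k^2\log(1+p/k^2)$. We obtain the priors by convex duality, as in Juditsky and Nemirovski (2009) and Polyanskiy and Wu (2019). The latter also use complex analysis for the dual problem. Unbiased estimation of a smooth surrogate is a device of Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011).

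Spectral norms of entrywise transforms of sample covariance matrices were bounded by Deshpande and Montanari (2016) and Fan and Montanari (2019). We need dependent variables, a transform whose size grows with $n$, and arbitrary polynomial dimension. For this we iterate an inequality of Pisier, as Adamczak and Wolff (2015) did for scalar functions, and then apply the iterated noncommutative Khintchine inequality. The invariance behind our pilot is that of the matrix angular Gaussian distribution (Chikuse, 1990). The selection rule follows Lepski (1990).

### 1.2. Structure of the article

Section 2 fixes the model and defines the estimator. Section 3 states the minimax bounds. Section 4 describes the critical level and the loss incurred by thresholding. Section 5 develops the main new ingredients, and Section 6 discusses what remains open. The results of Sections 3 and 4 are proved in Section 7.

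## 2. Preliminaries and model specification

### 2.1. Notation

We write $|v|$ for the Euclidean norm, $\|M\|$ for the spectral norm and $\circ$ for the entrywise product. The matrix $f[M]$ has off-diagonal entries $f(M_{ij})$ and zero diagonal. We often bound the norm of a symmetric matrix by its largest absolute row sum. We also use Schur's inequality $\|P\circ M\|\le\max_iP_{ii}\|M\|$ for $P\succeq0$.

Throughout, $L=\log n$, $z=x+iy$, and $Z$ is standard normal with density $\phi$. For a signed measure $\nu$ on $\mathbb R$, $\|\nu\|$ is its total variation and $\check\nu$ its reflection at zero. The squared Hellinger distance is $H^2(f_1,f_2)=\int(\sqrt{f_1}-\sqrt{f_2})^2$.

Two numbers $\eta,\delta\in(0,1/4)$ are fixed, and $n$ is large. Constants $C,\varepsilon>0$ and terms $o(1)$ may depend on $\eta$ and $\delta$, but are uniform in the other model parameters. A quantity is *negligible* if it is $O(n^{-D})$ for every $D$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

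We write $W\prec B$ if $|W|\le n^\gamma B$ w.o.p. for every $\gamma>0$. The random variables in our applications have $L^r$-norms at most $C_rn^C$, so events of negligible probability can be ignored in expectations. For deterministic $B\ge n^{-C}$, the relation $W\prec B$ is then equivalent to $\|W\|_{L^r}\prec B$ for every fixed $r$.

### 2.2. Sparsity condition

Let $\mathcal G_q(c,\Lambda)$ be the set of $p\times p$ correlation matrices with
$$
\#\{j\ne i:|\rho_{ij}|\ge s\}\le cs^{-q}\quad\text{for all }i\text{ and }s>0,\qquad\|\rho\|\le\Lambda. \tag{2.1}
$$
For $\Lambda=\infty$ this is the class $\mathcal G_{\mathrm w,q}(c)$ of Jurczak (2014). A constant $\Lambda$ corresponds to the subgaussian condition of Cai and Zhou (2012). Integration over $s$ gives, for $\ell>0$,
$$
\sum_{j\ne i}\min(\sqrt n\,|\rho_{ij}|,\ell)\le\frac{k\ell^{1-q}}{1-q}. \tag{2.2}
$$
The choice $\ell=\sqrt n$ shows that $\|\rho\|\le m/(1-q)$. Each row has at most $k$ off-diagonal entries of size $n^{-1/2}$ or more.

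### 2.3. Elliptical distributions

An elliptical vector has the law of $\mu+\xi AU$. Here $A\in\mathbb R^{p\times r}$ has rank $r$ and no zero row, $U$ is uniform on the unit sphere of $\mathbb R^r$, and $\xi>0$ is independent of $U$. Its correlation matrix $\rho$ is $AA^T$ rescaled to unit diagonal. All of $\mu$, $A$ and the law of $\xi$ are unknown, and $\xi$ need not have any moments.

### 2.4. The function $T$

Let $\mathcal U$ be the convex cone of subharmonic functions on $\mathbb C$ with $u\le0$ on $\mathbb R$ and $u(1)=0$. Put
$$
\psi_{t,a,b}(z)=ty^2+\min(tx^2-a,b).
$$
Then $T(a,b)=\inf\{t\ge0:u\le\psi_{t,a,b}\text{ for some }u\in\mathcal U\}$ for $a,b\ge0$.

**Lemma 2.1.** *The function $T$ is positively homogeneous, convex, nondecreasing in $a$ and nonincreasing in $b$. It satisfies $a\le T(a,b)\le2a$ and is continuous on $(0,\infty)^2$.*

*Proof.* The map $(t,a,b)\mapsto\psi_{t,a,b}$ is homogeneous, superadditive and monotone in each argument. This gives the first sentence. Evaluation at $z=1$ gives $T\ge a$. The function $y^2-(1-x)_+^2$ is $C^1$ with nonnegative Laplacian, belongs to $\mathcal U$, and is at most $\psi_{1,1/2,0}$. Hence $T\le2a$. A finite convex function on an open set is continuous. ∎

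We use the Phragmén–Lindelöf principle in the following form (Ransford, 1995, Section 2.3). Let a function be subharmonic near a closed strip of width $w$, nonpositive on its boundary, and at most $Ce^{\gamma|z|}$ inside, with $\gamma<\pi/w$. Then it is nonpositive on the strip.

### 2.5. Further model specification and the proposed estimator

We work under the following assumptions.

- $(A_1)$ The $X_l$ are i.i.d. elliptical with $\rho\in\mathcal G_q(c,\Lambda)$, where $0\le q\le1-\eta$.
- $(A_1^*)$ In addition, the $X_l$ are Gaussian.
- $(A_2)$ $n^\eta\le k/m\le n^{1/2-\eta}$.
- $(A_3)$ $n^\eta k^2/m\le p\le n^{1/\eta}$.
- $(A_4)$ $p\ge mn^{1/2+\eta}$.

For fixed $0<q<1$, $c\ge1$ and $\Lambda=\infty$, condition $(A_2)$ holds automatically for small $\eta$. Conditions $(A_3)$ and $(A_4)$ then follow from the assumptions of Jurczak (2014, Section 4).

The estimator is built in three steps.

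*Pilot.* Let $n_0=\lceil n/L\rceil$ and $K=\lceil L\rceil$. From the first $2n_0$ observations compute
$$
\hat\sigma_i=\prod_{l\le n_0}|X_{2l,i}-X_{2l-1,i}|^{1/n_0}.
$$
Divide the $i$-th coordinate of each remaining observation by $\hat\sigma_i$. Form $J=\lfloor(n-2n_0)/(K+1)\rfloor$ disjoint groups of $K+1$ of these observations. Let $\Pi_l$ be the orthogonal projection onto the span of the differences within group $l$. With $\bar n=JK\sim n$, put
$$
\hat Y=\frac p{\sqrt{\bar n}}\sum_{l=1}^J\Pi_l .
$$

*Denoising.* Call a pair $(k',m')$ with $m'\ge1$ *admissible* if it satisfies $(A_2)$ and $(A_3)$ with $\eta/2$ in place of $\eta$. For each such pair, Corollary 5.1 provides an odd smooth function $f_{k',m'}$, which also depends on $\delta$. Put
$$
\hat\rho_{k',m'}=I+\bar n^{-1/2}f_{k',m'}[\hat Y].
$$

*Selection.* Let $\hat m=\|I+\bar n^{-1/2}s_L[\hat Y]\|$, where $s_L(x)=\operatorname{sign}(x)(|x|-L)_+$. Restrict $k'$ and $m'$ to powers of two. Call $k'$ *available* if $(k',m')$ is admissible for some $m'\ge\hat m$, and let $\hat\rho_{k'}$ be the estimator with the smallest such $m'$. Let $\hat k$ be the smallest available $k'$ such that
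$$
\sqrt{\bar n}\,\|\hat\rho_{k'}-\hat\rho_{k''}\|\le k''\quad\text{for all available }k''\ge k'. \tag{2.3}
$$
The final estimator is $\hat\rho^{(\delta)}=\hat\rho_{\hat k}$, or $I$ if no value is available. It uses none of $q$, $c$ and $\Lambda$.

## 3. The minimax risk of estimation for sparse correlation matrices

Suprema below run over all distributions permitted by the stated assumptions, for given $q$, $c$ and $\Lambda$. Infima run over all estimators. Recall $R_n$ from (1.3).

**Theorem 3.1 (Minimax lower bound).** *Under $(A_1^*)$, $(A_2)$ and $(A_3)$,*
$$
\inf_{\hat\rho}\ \sup\ \mathbb E\|\hat\rho-\rho\|^2\ge(1-o(1))R_n .
$$
*This holds even if the means and variances are known.*

**Theorem 3.2 (Adaptive minimax upper bound).** *Under $(A_1)$–$(A_4)$,*
$$
\sup\ \mathbb E\|\hat\rho^{(\delta)}-\rho\|^2\le\big((1+\delta)^2+o(1)\big)R_n .
$$
*Hence there is a sequence $\delta_n\to0$, depending only on $\eta$, for which $\hat\rho^{(\delta_n)}$ has maximal risk $(1+o(1))R_n$ over all these classes simultaneously.*

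Two special cases follow from the homogeneity and continuity of $T$.

**Corollary 3.1.** *Let $p\le n^C$. In the Gaussian model and in the elliptical model the following hold.*

*(i) Let $0<q<1$ be fixed, $c\ge1$, and $p/c=n^{\beta+o(1)}$ with $\beta>\max(q,1/2)$. The minimax risk over $\mathcal G_{\mathrm w,q}(c)$ is*
$$
(1+o(1))\,\frac{T(\beta-q,\,q/2)^{1-q}}{(1-q)^2}\;c^2\Big(\frac{\log n}{n}\Big)^{1-q}.
$$

*(ii) Let $\Lambda\ge2$ be fixed, $k=n^{\gamma+o(1)}$ and $p=n^{\beta+o(1)}$, with $0<\gamma<1/2$ and $\beta>\max(2\gamma,1/2)$. The minimax risk over $\mathcal G_0(k,\Lambda)$ is*
$$
(1+o(1))\,T(\beta-2\gamma,\,\gamma)\,\frac{k^2\log n}{n}.
$$

Part (i) requires neither $p>n$ nor the bound $c\le Mn^{(1-q)/2}(\log p)^{-(3-q)/2}$. Both are assumed in the lower bounds of Cai and Zhou (2012) and Jurczak (2014).

**Remark 3.1.** Under $(A_2)$–$(A_4)$, $R_n$ is also the asymptotic minimax risk for Gaussian *covariance* matrices that satisfy (2.1) and $\Sigma_{ii}\le1$. The lower bound is immediate. For the upper bound, estimate the variances from $n_0$ observations, with errors at most $n^{-1/2}L^2$ w.o.p. Add independent normal noise to the other observations so as to raise the estimated variances to one. The resulting correlation matrix lies in $\mathcal G_q((1+o(1))c,2\Lambda)$. Its off-diagonal part differs from that of $\Sigma$ by $O(mn^{-1/2}L^2)=o(\sqrt{R_n})$ in norm. Now apply Theorem 3.2 with $\eta/2$.

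## 4. The critical level and threshold estimators

We know no closed formula for $T$, but its range can be found exactly.

**Proposition 4.1.** *For all $a,b>0$,*
$$
\frac4\pi\,a\le T(a,b)<2a .
$$
*Moreover, $T(a,b)/a$ tends to $2$ as $b/a\to0$ and to $4/\pi$ as $b/a\to\infty$.*

A *threshold rule* at level $t\ge0$ is an odd function $S$ such that $S(x)=0$ for $|x|\le t$, $|S(x)|\le|x|$ and $|S(x)-x|\le t$ (Rothman, Levina and Zhu, 2009). Hard and soft thresholding are examples. We consider two pilots $\hat r=(\hat r_{ij})$:

- Pearson's sample correlation, for which we put $\sigma=1$;
- $\sin(\frac\pi2\hat\tau_{ij})$, where $\hat\tau_{ij}$ is Kendall's tau, for which we put $\sigma=\pi/3$.

Both estimators of Jurczak (2014) have the form $I+S[\hat r]$.

**Theorem 4.1.** *Assume $(A_1^*)$, $(A_2)$ and $(A_3)$. For every deterministic sequence of threshold rules, at arbitrary levels,*
$$
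\sup\ \mathbb E\|I+S[\hat r]-\rho\|^2\ge(1-o(1))\Big(\frac{2\sigma^2a_n}{T(a_n,b_n)}\Big)^{1-q}R_n .
$$

By Proposition 4.1 and compactness, the factor in front of $R_n$ stays bounded away from one. So no threshold level is asymptotically minimax, even with full knowledge of the class. For large $b_n/a_n$ the factor approaches $(\pi/2)^{1-q}$ for Pearson's correlation and $(\pi^3/18)^{1-q}$ for Kendall's tau.

## 5. On priors, denoising functions and entrywise transforms

In Sections 5.1–5.3, $(k,m)$ is any admissible pair, $a=\log(pm/k^2)$, $b=\log(k/m)$ and $\lambda^2=T(a,b)$. Then $(a,b)/L$ lies in the compact set $[\eta/2,2/\eta]^2$, so $\lambda^2\asymp L$. We use repeatedly that
$$
e^{a+b}=p/k,\qquad e^{a+2b}=p/m,\qquad pe^{-a}=ke^b=k^2/m .
$$

### 5.1. Priors below the critical level

**Lemma 5.1.** *There is $\varepsilon>0$ with the following property. If $g$ is entire, $|g|^2\le\exp\psi_{1,a,b}$ on $\mathbb C$, and $|g|\le1$ on $[-L,L]$, then $|g(\theta)|\le n^{-\varepsilon}$ for all real $\theta$ with $|\theta|\le(1-\delta)\lambda$.*

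*Proof.* Suppose that $|g(\theta)|>n^{-\varepsilon}$. By continuity we may take $\theta\ne0$. The function
$$
u(z)=L^{-1}\log|g(\theta z)|^2-2\sqrt\varepsilon\,\operatorname{Re}(z-1)^2
$$
is subharmonic, and $u(1)>-2\varepsilon$. On the real line its first term is at most $b/L$, and it is nonpositive for $|x|\le L/|\theta|$. Since $L/|\theta|\to\infty$, the maximum of $u$ over $\mathbb R$ is attained at a point $x_0$ with $|x_0-1|\le\varepsilon^{1/4}$. The function $u(x_0z)-u(x_0)$ belongs to $\mathcal U$ and shows that
$$
T\Big(\frac aL-2\varepsilon,\frac bL+2\varepsilon\Big)\le(1+\varepsilon^{1/4})^2\Big((1-\delta)^2\,T\Big(\frac aL,\frac bL\Big)+2\sqrt\varepsilon\Big).
$$
For small $\varepsilon$ this contradicts the positivity and uniform continuity of $T$ on compact subsets of $(0,\infty)^2$. ∎

**Proposition 5.1.** *There is $\varepsilon>0$ with the following property. Let $\omega$ be a positive measure on $[0,(1-\delta)\lambda]$ with $\|\omega\|\le3k/p$. Then there is a positive measure $\nu$ on $[-3L,3L]$ with $\|\nu\|\le n^{-\varepsilon}k/p$ such that the probability measure $Q=(1-\|\omega+\nu\|)\delta_0+\omega+\nu$ satisfies*
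$$
H^2(Q*\phi,\check Q*\phi)\le n^{-\varepsilon}m/p .
$$

*Proof.* Let $\varepsilon_0$ be the constant of Lemma 5.1. Put $w=e^a\phi+e^{-b}$ and $\mathcal H=L^2(\mathbb R,w\,ds)$. If $\|f\|_{\mathcal H}\le1$, then $g=f*\phi$ is entire. We have
$$
|\phi(s-z)|=e^{y^2/2}\phi(s-x),\qquad\int\frac{\phi(s-x)^2}{\phi(s)}\,ds=e^{x^2},\qquad\int\phi^2\le1 .
$$
So two applications of the Cauchy–Schwarz inequality give $|g|^2\le\exp\psi_{1,a,b}$. By Lemma 5.1 and homogeneity, every $f\in\mathcal H$ satisfies
$$
\Big|\int f*\phi\;d(\omega-\check\omega)\Big|\le\frac{6k}{p}\,n^{-\varepsilon_0}\max\Big(\|f\|_{\mathcal H},\ \sup_{[-L,L]}|f*\phi|\Big).
$$
Extend this functional from the pairs $(f,f*\phi)$ to $\mathcal H\times C[-L,L]$ by the Hahn–Banach theorem. The Riesz theorems yield $f_0\in\mathcal H$ and a signed measure $\zeta$ on $[-L,L]$ with
$$
(\omega-\check\omega-\zeta)*\phi=f_0w,\qquad\|f_0\|_{\mathcal H}+\|\zeta\|\le6n^{-\varepsilon_0}k/p .
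$$
Since $w$ is even, we may replace $f_0$ and $\zeta$ by their odd parts. Then $\zeta^+$ is the reflection of $\zeta^-$.

Let $\nu$ be the sum of $\zeta^-$ and the uniform measure on $[-3L,3L]$ of mass $n^{-\varepsilon_0/2}k/p$. Then $Q-\check Q=\omega-\check\omega-\zeta$, which is supported in $[-L,L]$. On $[-2L,2L]$,
$$
Q*\phi\ge\frac\phi2+\frac{n^{-\varepsilon_0/2}e^{-a-b}}{12L}\ge n^{-\varepsilon_0}e^{-a}w .
$$
Bound $H^2$ by the chi-square integral on this interval and by the $L^1$-distance outside it. This gives
$$
H^2\le n^{\varepsilon_0}e^a\|f_0\|_{\mathcal H}^2+2\,\mathbb P(|Z|>L)\le37\,n^{-\varepsilon_0}m/p .
$$
Take $\varepsilon=\varepsilon_0/3$. ∎

### 5.2. Denoising above the critical level

We use the following case of Hörmander (1990, Theorem 4.4.2). If $\varphi$ is subharmonic on $\mathbb C$ and $\int|v|^2e^{-\varphi}<\infty$, then $\bar\partial w=v$ has a solution with
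$$
\int|w|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|v|^2e^{-\varphi}.
$$

**Proposition 5.2.** *There are $\varepsilon>0$ and, for every admissible pair, an odd entire function $g$, real on $\mathbb R$, such that*

1. *$0\le g'(\theta)\le1$ and $|g(\theta)-\theta|\le\min(|\theta|,(1+\delta)\lambda)$ for $\theta\in\mathbb R$;*
2. *$|g'|^2\le n^{-\varepsilon}\exp\psi_{1-\varepsilon,a,b}$ on $\mathbb C$;*
3. *$g$ has a zero of order at least $\varepsilon L$ at the origin.*

*Proof.* By compactness it suffices to treat $(a,b)/L$ in a neighbourhood of a fixed point $(a_0,b_0)$. Put $t=(1+\delta)T(a_0,b_0)$ and $\ell=\sqrt{tL}$. By continuity of $T$ there are $\gamma>0$ and $u\in\mathcal U$ with
$$
u\le\psi:=\psi_{t-\gamma,\,a_0+2\gamma,\,b_0-2\gamma}.
$$
We consider $a/L$ and $b/L$ within $\gamma$ of $a_0$ and $b_0$. After decreasing $\gamma$ we have $(1+\gamma)\ell\le(1+\delta)\lambda$ there. Put $N=L/2$. In this proof $\varepsilon$ is small, $C$ does not depend on $\varepsilon$, and $n$ is large in terms of $\varepsilon$.

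*An entire function dominated by $u$.* The Phragmén–Lindelöf principle on the strips $0\le\pm y\le1$ gives $u\le C|y|$ for $|y|\le1$. Let $u_\varepsilon$ be a radial mollification of $u$ of radius $\varepsilon$. It is continuous and subharmonic, and $u_\varepsilon(1)\ge0$.

Choose a smooth function $\chi$ that equals one near $z=1$ and has compact support in $\{u_\varepsilon>-\varepsilon\}$. Solve $\bar\partial w=\bar\partial\chi/(z-1)$ with the weight $\varphi=Nu_\varepsilon$. Then $h=\chi-(z-1)w$ is entire, $h(1)=1$, and
$$
\int|h|^2e^{-Nu_\varepsilon}(1+|z|^2)^{-3}\le C_\varepsilon e^{N\varepsilon}.
$$
The mean value inequality on discs of radius $\varepsilon$ yields
$$
|h(z)|^2\le C_\varepsilon(1+|z|)^6\exp\Big(N\varepsilon+N\sup_{|z'-z|\le2\varepsilon}u(z')\Big).
$$
The supremum is at most $\psi(z)+C\varepsilon(1+|y|)$ everywhere, and at most $C\varepsilon$ if $|y|\le\varepsilon$.

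*A density concentrated near one.* Define
$$
P(z)=z^{2\lceil\varepsilon N\rceil+1}\,h(z)\overline{h(\bar z)}\,e^{-2N\sqrt\varepsilon(z-1)^2}.
$$
This function is entire, $P(1)=1$, and $xP(x)\ge0$ on $\mathbb R$. The power of $z$ and the factor $C_\varepsilon(1+|z|)^6$ together are at most $\exp(C\varepsilon N(1+|z-1|^2))$. Hence
$$
N^{-1}\log|P(z)|\le C\varepsilon-\sqrt\varepsilon(x-1)^2+\begin{cases}\psi(z)+3\sqrt\varepsilon\,y^2&\text{for all }z,\\0&\text{for }|y|\le\varepsilon.\end{cases} \tag{5.1}
$$
By Cauchy's estimate, $|P'|\le e^{C\varepsilon N}$ on $\mathbb R$. Therefore $I_P=\int_{\mathbb R}|P|\ge e^{-C\varepsilon N}$. If $W$ has density $|P|/I_P$, the second case of (5.1) gives $\mathbb E|W|\le1+C\varepsilon^{1/4}\le1+\gamma$.

*The function $g$.* Define $g$ by $g(0)=g'(0)=0$ and
$$
g''(z)=\frac{P(z/\ell)-P(-z/\ell)}{\ell\,I_P}.
$$
It is odd and satisfies (3). On $(0,\infty)$, $g''$ is the density of $\ell|W|$. So for $\theta\ge0$ we have $g'(\theta)=\mathbb P(\ell|W|\le\theta)$ and $\theta-g(\theta)=\mathbb E\min(\theta,\ell|W|)$. This proves (1).

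Finally, integrate $g''$ first along the real axis and then vertically. Since $\psi$ is nondecreasing in $|x|$ and $|y|$, (5.1) gives
$$
\log|g'(\ell z)|^2\le L\big(\psi(z)+C\varepsilon+4\sqrt\varepsilon\,y^2\big).
$$
As $\ell^2=tL$, this implies (2) when $\varepsilon$ is small compared with $\gamma$. ∎

The denoising function is the unbiased estimator of $g(\theta)$ from the observation $\theta+Z$.

**Corollary 5.1.** *Let $f(s)=f_{k,m}(s)=\mathbb E\,g(s+iZ)$ for $s\in\mathbb R$. This function is real, odd and smooth. After decreasing $\varepsilon$, the following hold with*
$$
F(s)=n^{-\varepsilon}\min\big(e^{(1-\varepsilon)s^2/4-a/2},\,e^{b/2}\big).
$$

*(a) $|f^{(j)}(s')|\le C_jF(s)$ for $j\ge1$ and $|s'-s|\le1$.*

*(b) $\mathbb Ef^{(j)}(\theta+\sqrt vZ)=\mathbb Eg^{(j)}(\theta+\sqrt{v-1}\,Z)$ for $j\ge0$ and $v>0$. The root is imaginary if $v<1$.*

*(c) For fixed $j$, the expectation in (b) is negligible, uniformly in $|\theta|\le2$ and $|v-1|\le n^{-1/4}$.*

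*Proof.* By Cauchy's estimates, $|g^{(j)}|^2\le C_jn^{-\varepsilon}\exp\psi_{1-\varepsilon/2,a,b}$ for $j\ge1$. This justifies differentiation under the expectation and a shift of the contour. For every real $x$,
$$
f^{(j)}(s)=\frac1{\sqrt{2\pi}}\int g^{(j)}(x+iy)\,e^{(x+iy-s)^2/2}\,dy .
$$
The choices $x=s/2$ and $x=s$ give
$$
|f^{(j)}(s)|\le C_jn^{-\varepsilon/2}\min\big(e^{(1-\varepsilon/4)s^2/4-a/2},\,e^{b/2}\big).
$$
This implies (a) with $\varepsilon/8$ in place of $\varepsilon$.

For (b), let $Z,Z',Z''$ be independent standard normal variables. Then $\sqrt vZ+iZ'$ has the law of $\sqrt{v-1}\,Z+\sqrt{\min(v,1)}\,(Z'+iZ'')$. The last term is rotation invariant and drops out by the mean value property.

For (c), note that $|g|\le n^C$ on $|z|\le\sqrt L$. By (3) and the Schwarz lemma, $|g|\le n^C(4/\sqrt L)^{\varepsilon L}$ on $|z|\le4$. So $g^{(j)}$ is negligible on $|z|\le3$. This handles $|Z|\le n^{1/8}$. The contribution of $|Z|>n^{1/8}$ is negligible by the growth bound. ∎

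### 5.3. Entrywise transforms of Gaussian sample covariances

Let $G$ be an $\bar n\times p$ matrix with independent $\mathcal N_p(0,\Sigma)$ rows and with columns $x_1,\dots,x_p$. Put $Y=\bar n^{-1/2}G^TG$ and $\theta=\sqrt{\bar n}\,\Sigma$. Call a pair $i\ne j$ *strong* if $|\theta_{ij}|>1$, and *weak* otherwise. In this subsection we assume
$$
|\Sigma_{ii}-1|\le n^{-1/2}L^2,\qquad\|\Sigma\|\le Cm,\qquad\text{each row has at most }k\text{ strong pairs}. \tag{5.2}
$$
Let $G^0=G,G^1,G^2,\dots$ be independent copies, with columns $x_j^l$. Write $G^l=\Gamma^l\Sigma^{1/2}$, where $\Gamma^l$ has independent standard normal entries.

We use two known inequalities. The first is due to Pisier (1986, Theorem 2.2). If $\Phi$ is a smooth matrix-valued map whose derivatives grow polynomially, then for $r\ge1$,
$$
\big\|\Phi(\Gamma^0)-\mathbb E\Phi(\Gamma^0)\big\|_{L^r}\le\frac\pi2\,\big\|D\Phi(\Gamma^0)[\Gamma^1]\big\|_{L^r}. \tag{5.3}
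$$

The second is the iterated noncommutative Khintchine inequality (Haagerup and Pisier, 1993; Bandeira et al., 2024, Theorem 2.4). Consider a matrix with entries
$$
\sum_{\alpha_1,\dots,\alpha_s}\mathcal A_{ij\alpha_1\dots\alpha_s}\Gamma^1_{\alpha_1}\cdots\Gamma^s_{\alpha_s},
$$
where every index takes at most $n^C$ values. For $E\subset\{1,\dots,s\}$, arrange the coefficients in a matrix $\mathcal A_E$ with row index $(i,(\alpha_l)_{l\in E})$ and column index $(j,(\alpha_l)_{l\notin E})$. Then the expected norm is at most $C_sL^{s/2}\max_E\|\mathcal A_E\|$. By Gaussian hypercontractivity the same holds for each $L^r$-norm, with a constant $C_{s,r}$.

**Lemma 5.2.** *Fix $s\ge1$. Let $M$ be a deterministic $p\times p$ matrix whose rows and columns have squared length at most $V$. Let $w_i^l\in\mathbb R^{\bar n}$ be deterministic with $|w_i^l|\le2$, and let $W^l=(\langle w_i^l,w_j^l\rangle)_{ij}$. Then, uniformly in these data,*
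$$
\Big\|\Big(M_{ij}\prod_{l=1}^s\langle w_i^l,x_j^l\rangle\Big)_{ij}\Big\|^2\prec mV+\big\|(MM^T)\circ W^1\circ\dots\circ W^s\big\| .
$$

*Proof.* Let $v_j$ be the $j$-th column of $\Sigma^{1/2}$, so that $\langle w_i^l,x_j^l\rangle=\langle\Gamma^l,w_i^l\otimes v_j\rangle$. The $(i,j)$ block of $\mathcal A_E$ is
$$
M_{ij}\Big(\bigotimes_{l\in E}w_i^l\otimes v_j\Big)\Big(\bigotimes_{l\notin E}w_i^l\otimes v_j\Big)^T .
$$
If $E$ is empty, then $\mathcal A_E\mathcal A_E^T=(M\operatorname{diag}(\Sigma_{jj}^s)M^T)\circ W^1\circ\dots\circ W^s$. By the Schur product theorem this is at most $2^s(MM^T)\circ W^1\circ\dots\circ W^s$.

If $E$ is not empty, then after a permutation of the rows the $j$-th block column is $v_j\otimes B_j$, where $B_j$ has squared Frobenius norm at most $C_sV$. Thus $\mathcal A_E=(\Sigma^{1/2}\otimes I)\operatorname{diag}(B_1,\dots,B_p)$, and $\|\mathcal A_E\|^2\le C_s\|\Sigma\|V$. ∎

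**Proposition 5.3.** *Under (5.2), with $f$, $F$ and $\varepsilon$ from Corollary 5.1,*

*(a) $V:=\max_i\sum_{j\ne i}F(Y_{ij})^2\prec n^{-2\varepsilon}k^2/m$;*

*(b) $\|f[Y]-\mathbb Ef[Y]\|\prec n^{-\varepsilon}k$;*

*(c) $|\mathbb Ef(Y_{ij})-\theta_{ij}|\le\min(|\theta_{ij}|,(1+\delta)\lambda)+C\,\mathbf 1\{|\theta_{ij}|>1\}+1/p$ for $i\ne j$.*

*Proof.* Given $x_i$, the vector $(Y_{ij})_{j\ne i}$ is Gaussian, with means and covariances
$$
\frac{|x_i|^2}{\bar n}\,\frac{\theta_{ij}}{\Sigma_{ii}},\qquad\frac{|x_i|^2}{\bar n}\Big(\Sigma_{jj'}-\frac{\Sigma_{ij}\Sigma_{ij'}}{\Sigma_{ii}}\Big).
$$
We have $\big||x_i|^2/\bar n-1\big|\le n^{-1/3}$ w.o.p. On this event the conditional covariance matrix has norm at most $Cm$, and for a weak pair
$$
Y_{ij}\mid x_i\sim\mathcal N(\theta',v)\quad\text{with}\quad|\theta'|\le2,\quad|v-1|\le n^{-1/4}. \tag{5.4}
$$

*Proof of (a).* By (5.4), a weak pair has $\mathbb E[F(Y_{ij})^2\mid x_i]\le Cn^{-2\varepsilon}e^{-a}$. So the conditional mean of the $i$-th sum is at most
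$$
Cn^{-2\varepsilon}(pe^{-a}+ke^b)=2Cn^{-2\varepsilon}k^2/m .
$$
The function $F$ is Lipschitz with constant $C\sqrt L\,n^{-\varepsilon}e^{b/2}$, and hence so is $y\mapsto(\sum_jF(y_j)^2)^{1/2}$. By Gaussian concentration, the root of the $i$-th sum deviates from its conditional mean by an amount $\prec n^{-\varepsilon}\sqrt{me^b}$. Since $me^b=k\le k^2/m$, (a) follows.

*Proof of (b), strong pairs.* Put $Y^{ll'}=\bar n^{-1/2}(G^l)^TG^{l'}$ and $S^l=\bar n^{-1}(G^l)^TG^l$. Then
$$
\max_{i,j}|Y_{ij}^{ll'}|\prec1\quad(l\ne l'),\qquad\max_{i,j}|S^l_{ij}-\Sigma_{ij}|\prec n^{-1/2}. \tag{5.5}
$$
Let $M$ be the restriction of $f'[Y]$ to the strong pairs. The derivative of the strong part of $f[Y]$ is $M\circ(Y^{01}+Y^{10})$. By (5.3) and symmetry it suffices to bound $M\circ Y^{01}$.

Apply Lemma 5.2 conditionally on $G^0$, with $s=1$ and $w_i=x_i/\sqrt{\bar n}$. The absolute row sums of $M$ are at most $C\sqrt{kV}$, so those of $MM^T$ are at most $CkV$. By Schur's inequality and (5.5),
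$$
\|(MM^T)\circ S^0\|\le CV\|\Sigma\|+CkV\max_{i,j}|S_{ij}^0-\Sigma_{ij}|\prec mV ,
$$
because $k\le m\sqrt n$. By (a), the centred strong part has norm $\prec n^{-\varepsilon}k$.

*Proof of (b), weak pairs.* Let $\Phi(\Gamma^0)$ be the restriction of $f[Y]$ to the weak pairs. Fix an integer $s\ge4/\eta$, so that $n^{s/2}\ge p$. Applying (5.3) $4s$ times, conditionally on the directions already introduced, gives
$$
\|\Phi-\mathbb E\Phi\|_{L^r}\le C\sum_{d=1}^{4s-1}\big\|(\mathbb ED^d\Phi)[\Gamma^1,\dots,\Gamma^d]\big\|_{L^r}+C\big\|D^{4s}\Phi(\Gamma^0)[\Gamma^1,\dots,\Gamma^{4s}]\big\|_{L^r}. \tag{5.6}
$$

We first show that the sum is negligible. The form $\mathbb ED^d\Phi$ has polynomially many coefficients. By Gaussian integration by parts, each equals $\mathbb E[f(Y_{ij})\mathsf H(\Gamma^0)]$ for a weak pair and a multivariate Hermite polynomial $\mathsf H$ of degree $d$. Given $x_i$, the matrix $\Gamma^0$ is Gaussian and $Y_{ij}$ is a linear function of it. Hence $\mathbb E[\mathsf H\mid x_i,Y_{ij}]$ is a polynomial in $Y_{ij}$ of degree at most $d$. Expanding it in the Hermite basis of the law (5.4) gives
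$$
\big(\mathbb E[f(Y_{ij})\mathsf H\mid x_i]\big)^2\le\mathbb E[\mathsf H^2\mid x_i]\sum_{e=0}^d\frac{v^e}{e!}\big(\mathbb Ef^{(e)}(\theta'+\sqrt vZ)\big)^2 .
$$
By Corollary 5.1(c) all coefficients are negligible, and so is the sum in (5.6).

Now consider the last term of (5.6). Since $Y$ is quadratic in $\Gamma^0$, the chain rule writes the derivative as a sum over partitions of $\{1,\dots,4s\}$ into singletons and pairs. A partition with $d\ge2s$ blocks contributes the entrywise product of the weak part of $f^{(d)}[Y]$ with one factor per block. This factor is $Y^{0l}+Y^{l0}$ for a singleton $\{l\}$ and $Y^{ll'}+Y^{l'l}$ for a pair $\{l,l'\}$.

Expand the products. In each resulting term, every factor has a nonzero superscript, and no nonzero superscript occurs twice. After transposing the term if necessary, we can choose $s$ factors $Y^{l'l}$ with $l\ne0$. Condition on all copies except these $s$ matrices $G^l$, and absorb $f^{(d)}[Y]$ and the other factors into a matrix $M$. By (5.5), its rows and columns have squared length $\prec V$.

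Lemma 5.2 applies, and each Gram matrix $W^l$ is one of the matrices $S^{l'}$. By (5.5) and $\sum_j\Sigma_{ij}^2\le\Sigma_{ii}\|\Sigma\|$,
$$
\|W^1\circ\dots\circ W^s\|\prec\max_i\sum_j|\Sigma_{ij}|^s+pn^{-s/2}\le Cm .
$$
Schur's inequality now shows that each term has squared norm $\prec mV\prec n^{-2\varepsilon}k^2$. This proves (b).

*Proof of (c).* For a weak pair, $\mathbb Ef(Y_{ij})$ is negligible by (5.4) and Corollary 5.1(c).

For a strong pair, $Y_{ij}-\theta_{ij}$ is a normalized sum of $\bar n$ centred i.i.d. variables with bounded third moments. Its variance $v=\Sigma_{ii}\Sigma_{jj}+\Sigma_{ij}^2$ lies in $[1-2n^{-1/2}L^2,3]$. The derivatives $f'$ and $f'''$ are bounded by $Ce^{b/2}\le Cn^{1/4}$. Lindeberg's replacement argument, followed by a change of the variance to $v'=\max(v,1)$, gives
$$
\mathbb Ef(Y_{ij})=\mathbb Ef(\theta_{ij}+\sqrt{v'}Z)+o(1)=\mathbb Eg(\theta_{ij}+\sqrt{v'-1}\,Z)+o(1).
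$$
The claim follows from Proposition 5.2(1), since $g$ is $1$-Lipschitz on $\mathbb R$. ∎

### 5.4. The pilot for elliptical observations

**Lemma 5.3.** *Assume $(A_1)$ and $(A_4)$. The first $2n_0$ observations determine a matrix $\Sigma=D\rho D$, with $D$ positive diagonal and $\operatorname{tr}\Sigma=p$, such that $\max_i|\Sigma_{ii}-1|\le n^{-1/2}L^2$ w.o.p. Conditionally on these observations and on this event, $\hat Y$ can be coupled with $Y=\bar n^{-1/2}G^TG$, where $G$ has independent $\mathcal N_p(0,\Sigma)$ rows, so that $\Delta=\hat Y-Y$ satisfies*
$$
\max_{i,j}|\Delta_{ij}|\le1\ \text{ w.o.p.},\qquad\max_i\sum_j\Delta_{ij}^2\prec\|\rho\| .
$$

*Proof.* Put $\kappa=\|\rho\|/p\le Cn^{-1/2-\eta}$. The rank $r$ of $\rho$ is at least $1/\kappa>K+1$.

Each difference $X_{2l}-X_{2l-1}$ is $A$ times a nonzero rotation invariant vector. It can therefore be represented as a positive random multiple of an $\mathcal N_p(0,AA^T)$ vector. Thus $\log\hat\sigma_i$ is the sum of $\frac12\log(AA^T)_{ii}$, a term that does not depend on $i$, and an average of $n_0$ independent copies of $\log|Z|-\mathbb E\log|Z|$. Let $\Sigma$ be the multiple of $((AA^T)_{ij}/\hat\sigma_i\hat\sigma_j)_{ij}$ with trace $p$. Since $\log|Z|$ is subexponential, Bernstein's inequality gives the first claim.

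Now condition on the first $2n_0$ observations. The differences of $K+1$ independent copies of $\xi U$ span a $K$-dimensional subspace of $\mathbb R^r$ with a rotation invariant law. This is also the law of the span of $K$ standard normal vectors. Hence we may write $\Pi_l=G_l^T(G_lG_l^T)^{-1}G_l$, where the $G_l$ are independent $K\times p$ matrices with independent $\mathcal N_p(0,\Sigma)$ rows. Stack them to form $G$. With $W_l=G_lG_l^T/p$,
$$
\Delta=\bar n^{-1/2}\sum_{l=1}^JG_l^T(W_l^{-1}-I)G_l .
$$
The entries of $W_l-I$ are centred Gaussian quadratic forms with variance at most $2\operatorname{tr}\Sigma^2/p^2\le C\kappa$. So $\|W_l-I\|\prec\sqrt\kappa$, and every entry of every summand is $\prec\sqrt\kappa$. These entries have polynomially bounded moments because $\|G_l^TW_l^{-1}G_l\|=p$. The Marcinkiewicz–Zygmund inequality gives $\Delta_{ij}-\mathbb E\Delta_{ij}\prec\sqrt\kappa$.

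For the mean, write $W_l^{-1}-I=-(W_l-I)+(W_l-I)^2W_l^{-1}$. For a unit vector $v$, Wick's formula gives
$$
\mathbb E\,e_i^TG_l^T(W_l-I)G_lv=K(K+1)\,e_i^T\Sigma^2v/p .
$$
This quantity and the contribution of the quadratic term are both $\prec\kappa(1+v^T\Sigma v)^{1/2}$. Consequently,
$$
|e_i^T(\mathbb E\Delta)v|\prec n^{-\eta}(1+v^T\Sigma v)^{1/2}.
$$
The choice $v=e_j$ gives $\mathbb E\Delta_{ij}\prec n^{-\eta}$. The supremum over $v$ gives $\sum_j(\mathbb E\Delta_{ij})^2\prec\|\rho\|$. Since $p\kappa=\|\rho\|$, both claims follow. ∎

## 6. Summary and discussion

We have found the asymptotic minimax risk for sparse correlation matrices under the squared spectral norm. It is the same in the Gaussian and the elliptical model, it can be attained adaptively, and it is strictly smaller than the maximal risk of thresholding Pearson's correlation or Kendall's tau. Both bounds come from the extremal problem (1.2). Its infeasibility below $T$ produces the priors, and its feasibility above $T$ produces the estimator.

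Assumption $(A_2)$ requires $k/m$ to grow like a power of $n$. This excludes bounded effective sparsity. It also excludes the class $\mathcal G_{\mathrm w,0}(c)$ without an eigenvalue bound, for which $k/m\le1$. There the noise on blocks of strongly correlated variables can be of the same order as the bias, and we have not determined the constant. Superpolynomial dimension is not covered either.

The result is asymptotic, and the error terms decay slowly. The function $f$ comes from an existence argument, and we make no claim about its performance at moderate sample sizes. An explicit and numerically stable version would be valuable.

Finally, our estimator is not invariant under monotone transformations of the coordinates. Theorem 3.1 remains valid for the larger nonparanormal and transelliptical families. Whether a rank-based estimator attains $R_n$ there is open.

## 7. Proofs of Sections 3 and 4

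Here $k$ and $m$ are again the parameters (1.1) of the class. Note that $\sqrt{nR_n}=k\lambda_n^{1-q}/(1-q)$.

Both lower bounds use the same family of matrices. Put
$$
h=\lceil m/L\rceil,\qquad d=\lfloor p/(2h)\rfloor,\qquad\bar k=k/h .
$$
Then $n^\eta\le\bar k\le n^{1/2-\eta}L$, $h-1\le\delta c$ and $2h\le\Lambda$. Call a $d\times d$ matrix $\Theta$ *regular* if its entries are bounded by $3L$ in modulus and, for every $s>0$, each row and each column has at most $(1-\delta)\bar k\max(s,1)^{-q}$ entries of modulus at least $s$.

If $\sqrt nB$ is regular, then $\|B\|\le3L\bar k/\sqrt n=o(1)$. Hence
$$
R(B)=\begin{pmatrix}I&B\\B^T&I\end{pmatrix}
$$
is a correlation matrix. Repeat each coordinate of an $\mathcal N_{2d}(0,R(B))$ vector $h$ times, and append $p-2dh$ independent standard normal coordinates. The resulting correlation matrix $\rho(B)$ has norm at most $2h\le\Lambda$. For $s\le1$, each of its rows has at most $h-1+(1-\delta)cs^{-q}\le cs^{-q}$ off-diagonal entries of modulus at least $s$. Thus $\rho(B)\in\mathcal G_q(c,\Lambda)$.

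Given an estimator $\hat\rho$, let $\hat B$ consist of its averages over the $h\times h$ blocks that correspond to $B$. Testing against vectors that are constant on blocks gives
$$
\|\hat\rho-\rho(B)\|\ge h\,\|\hat B-B\|. \tag{7.1}
$$

**Proof of Theorem 3.1.**

*The prior.* Let $\ell=(1-\delta)\lambda_n$. Define a measure $\omega$ on $[1,\ell]$ by
$$
\omega([s,\ell])=(1-2\delta)\,\frac{\bar k}{d}\,s^{-q},\qquad1\le s\le\ell .
$$
Its mass is at most $3k/p$. Take $\nu$ and $Q$ from Proposition 5.1. Then
$$
d\,\|\nu\|\le n^{-\varepsilon}\bar k,\qquad d\,H^2(Q*\phi,\check Q*\phi)\le n^{-\varepsilon}L\to0. \tag{7.2}
$$
Draw a $d\times d$ matrix with i.i.d. entries from $Q$, and multiply its rows by independent uniform signs $\varsigma_1,\dots,\varsigma_d$. Call the result $\Theta$.

For $0<s\le3L$, the expected number of entries of modulus at least $s$ in a row or column is at most $(1-2\delta+o(1))\bar k\max(s,1)^{-q}$. This bound exceeds $n^{\eta/2}$. Apply Chernoff's inequality to the number of nonzero entries and to the levels $s=(1+\delta/2)^j\le3L$, $j\ge0$. It follows that $\Theta$ is regular w.o.p. Put $B=(1-\delta)\Theta/\sqrt n$ if $\Theta$ is regular, and $B=0$ otherwise.

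By Chebyshev's inequality, the $i$-th row sum of $\Theta$ equals $\varsigma_iM(1+o_{\mathbb P}(1))$, where
$$
M=d\int s\,Q(ds)=(1-2\delta+o(1))\,\frac{\bar k\ell^{1-q}}{1-q}. \tag{7.3}
$$

*The signs cannot be recovered.* We show that the joint law of $\varsigma_1$ and the sample is within $o(1)$ of a product law in total variation. Repeated and appended coordinates carry no information, so we may take the sample from $\mathcal N_{2d}(0,R(B))$.

Let $x\in\mathbb R^n$ contain the observations of the first variable. It is standard normal and independent of $(\varsigma,\Theta)$. Let $v$ be the first column of $R(B)$ without its diagonal entry, and let $R_-$ be $R(B)$ without its first row and column. Given $x$ and a regular $\Theta$, the remaining parts of the observations are independent with laws $\mathcal N(x_lv,R_--vv^T)$.

Replace this covariance matrix by $R_-$. Since $\|R_--I\|=o(1)$, the Kullback–Leibler divergence between the two conditional laws is at most
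$$
Cn|v|^4\le C\bar k^2L^4/n\to0 .
$$
In the modified experiment, apply an orthogonal transformation of $\mathbb R^n$ that maps $x$ to $|x|e_1$. The data become one $\mathcal N(|x|v,R_-)$ vector and $n-1$ independent $\mathcal N(0,R_-)$ vectors.

Here $|x|v=\beta\,(0,\Theta_1)$, where $\Theta_1$ is the first row of $\Theta$ and $\beta=(1-\delta)|x|/\sqrt n$. With probability tending to one, $R_-\succeq\beta^2I$. The first vector can then be generated from $\Theta_1+\mathbf Z$, where $\mathbf Z\sim\mathcal N_d(0,I)$: add to $\beta\,(0,\Theta_1+\mathbf Z)$ independent normal noise with covariance $R_--\beta^2(0\oplus I_d)$. For regular $\Theta$, the matrix $R_-$ is determined by the other rows.

Thus, up to $o(1)$ in total variation, the sample is a function of $\Theta_1+\mathbf Z$ and of variables independent of $(\varsigma_1,\Theta_1,\mathbf Z)$. Given $\varsigma_1=\pm1$, the vector $\Theta_1+\mathbf Z$ has law $(Q*\phi)^{\otimes d}$ or $(\check Q*\phi)^{\otimes d}$. By (7.2), the total variation distance between these laws tends to zero. This proves the assertion, and by symmetry it holds for every $\varsigma_i$.

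*Conclusion.* Every statistic $\hat s$ with $|\hat s|\le2$ therefore has $\mathbb E\,\hat s\varsigma_i=o(1)$, and so $\mathbb E(\hat s-\varsigma_i)^2\ge1-o(1)$. Apply this to $\sqrt n(\hat B\mathbf 1)_i/((1-\delta)M)$, truncated to $[-2,2]$. Since $\sqrt n(B\mathbf 1)_i/((1-\delta)M)=\varsigma_i+o_{\mathbb P}(1)$, we obtain
$$
\mathbb E\|\hat B-B\|^2\ge\frac1d\sum_{i=1}^d\mathbb E\big((\hat B-B)\mathbf 1\big)_i^2\ge(1-o(1))\frac{(1-\delta)^2M^2}{n}.
$$
By (7.1) and (7.3), the Bayes risk is at least $((1-2\delta)^6-o(1))R_n$. Let $\delta\to0$. ∎

**Proof of Theorem 3.2.** Condition as in Lemma 5.3, and put $\theta=\sqrt{\bar n}\,\Sigma$. Since $\bar n\le n(1-2/L)$, we have $|\theta_{ij}|\le\sqrt n|\rho_{ij}|$. So each row has at most $k$ strong pairs, and (2.2) holds with $|\theta_{ij}|$ in place of $\sqrt n|\rho_{ij}|$. Denoting off-diagonal parts by the subscript "off", we also have
$$
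\sqrt{\bar n}\,\|(\Sigma-\rho)_{\rm off}\|\le CL^2\|\rho\|. \tag{7.4}
$$

*A fixed pair.* Let $(k',m')$ be admissible with $k'\ge k$ and $\|\rho\|\le2m'$. Let $f=f_{k',m'}$, and let $\lambda'$ be the corresponding level. Condition (5.2) holds for this pair. Decompose
$$
\sqrt{\bar n}(\hat\rho_{k',m'}-\rho)=(f[\hat Y]-f[Y])+(f[Y]-\mathbb Ef[Y])+(\mathbb Ef[Y]-\theta_{\rm off})+\sqrt{\bar n}(\Sigma-\rho)_{\rm off}.
$$
By Lemma 5.3, Corollary 5.1(a), the Cauchy–Schwarz inequality and Proposition 5.3(a), the first term has norm w.o.p. at most
$$
C\max_i\sum_{j\ne i}|\Delta_{ij}|F(Y_{ij})\prec\sqrt{m'V}\prec n^{-\varepsilon}k' .
$$
The second term is bounded by Proposition 5.3(b). The row sums of the third are bounded by Proposition 5.3(c) and (2.2). The fourth has norm at most $CL^2n^{-\eta/2}k'$ by (7.4). Hence, for some $\varepsilon'>0$ and w.o.p.,
$$
\sqrt{\bar n}\,\|\hat\rho_{k',m'}-\rho\|\le\frac{k\,((1+\delta)\lambda')^{1-q}}{1-q}+Ck+n^{-\varepsilon'}k'. \tag{7.5}
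$$
There are $O(L^2)$ admissible pairs of powers of two. So (7.5) holds w.o.p. simultaneously for all of them with $k'\ge k$ and $\|\rho\|\le2m'$.

*The choice of $m'$.* By Bernstein's inequality and Lemma 5.3, $\max_{i,j}|\hat Y_{ij}-\theta_{ij}|\le L$ w.o.p. In that case $|s_L(\hat Y_{ij})-\theta_{ij}|\le\min(|\theta_{ij}|,2L)$. By (2.2) and (7.4),
$$
\big|\hat m-\|\rho\|\big|\le CkL/\sqrt n+o(\|\rho\|).
$$
This has two consequences. First, every admissible pair with $k'\ge k$ and $m'\ge\hat m$ satisfies $\|\rho\|\le2m'$, because $k'L/\sqrt n=o(m')$. So (7.5) applies to $\hat\rho_{k'}$ for every available $k'\ge k$.

Second, $\hat m\le Cm$. Hence every power of two $k'\in[k,2kL]$ is available, with $m'\le Cm$. For these values Lemma 2.1 gives
$$
\lambda'^2\le T(a_n+\log C,\,b_n-\log C)=(1+o(1))\lambda_n^2 .
$$
Since $\lambda_n^{1-q}\to\infty$, inequality (7.5) yields
$$
\|\hat\rho_{k'}-\rho\|\le(1+\delta+o(1))\sqrt{R_n}\qquad\text{for }k'\in[k,2kL]. \tag{7.6}
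$$

*The choice of $k'$.* For available $k'\ge kL$, the right side of (7.5) is at most $Ck\sqrt L+n^{-\varepsilon'}k'\le k'/2$. All these values therefore satisfy (2.3), and $\hat k\le2kL$. If $\hat k\ge k$, then (7.6) applies to $\hat\rho^{(\delta)}$. If $\hat k<k$, let $k''$ be the power of two in $[k,2k)$. Then (7.6) applies to $\hat\rho_{k''}$, and by (2.3),
$$
\|\hat\rho_{\hat k}-\hat\rho_{k''}\|\le2k/\sqrt{\bar n}=o(\sqrt{R_n}).
$$

Thus $\|\hat\rho^{(\delta)}-\rho\|\le(1+\delta+o(1))\sqrt{R_n}$ w.o.p. The loss is always at most $n^C$, and $R_n\ge1/n$, so the risk bound follows. All error terms are uniform over the classes. A diagonal argument gives the sequence $\delta_n$. ∎

**Proof of Proposition 4.1.** We use elliptic coordinates $z=\cos\zeta$, $\zeta=\alpha+i\beta$. In these coordinates $|z|^2=\frac12(\cos2\alpha+\cosh2\beta)$.

*The bound $T\ge4a/\pi$.* By homogeneity it suffices to show that $u\in\mathcal U$ and $u\le|z|^2-a$ imply $a\le\pi/4$. The function
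$$
u(\cos\zeta)-\tfrac12\sin2\alpha\cosh2\beta+4a\alpha/\pi
$$
is subharmonic. It is nonpositive on the lines $\alpha=0$ and $\alpha=\pi/4$, and at most $Ce^{2|\beta|}$ between them. By the Phragmén–Lindelöf principle it is nonpositive on this strip. Since the cosine is even,
$$
u(\cos\zeta)\le|\alpha|\,(\cosh2\beta-4a/\pi)\qquad\text{for }|\alpha|\le\pi/4 .
$$
If $a>\pi/4$, the averages of $u(\cos\zeta)$ over small circles around $\zeta=0$ are negative. This contradicts $u(1)=0$.

*The limit as $b/a\to\infty$.* The strip $0\le\alpha\le\pi/4$ is mapped onto $\Omega=\{x>0,\ x^2-y^2\ge1/2\}$. Define an even function $u_*$ by
$$
u_*=\tfrac12\sin2\alpha\cosh2\beta-\alpha\ \text{ on }\Omega,\qquad u_*=|z|^2-\frac\pi4\ \text{ outside }\Omega\cup(-\Omega).
$$
With $s=\pi/4-\alpha$, we have on $\Omega$
$$
|z|^2-\frac\pi4-u_*=\sin^2s\,\cosh2\beta+\tfrac12\sin2s-s .
$$
This vanishes to second order at $s=0$. It is nonnegative, because its derivative in $s$ is at least $\sin2s+\cos2s-1\ge0$. So $u_*\le|z|^2-\pi/4$, and $u_*$ is $C^1$ across $\partial\Omega$.

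Inside $\Omega$, away from the ray $[1,\infty)$, the function $u_*=\operatorname{Re}(\frac12\sin2\zeta-\zeta)$ is harmonic, with $|\nabla u_*|=2|1-z^2|^{1/2}$. It vanishes on the ray and is nonnegative near each point of $(1,\infty)$. Hence $u_*$ is subharmonic away from $\pm1$, and by continuity everywhere. It is nonpositive on $\mathbb R$, so $u_*\in\mathcal U$.

Put $w=u_*+\pi/4-y^2$. Then $w\le x^2$, and $\Delta w\ge-2$ as a distribution. For $|z|\ge1$ we have $|w|\le C|z|^2$ and $|\nabla w|\le C|z|$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. For $\gamma>0$ define
$$
u=(1+\gamma)y^2-\frac\pi4+\chi(\varepsilon\log|z|)\,w .
$$
Then $\Delta u\ge2\gamma-C\varepsilon\ge0$ for small $\varepsilon$. Also $u(1)=0$, and $u\le0$ on $\mathbb R$ because $w\le\pi/4$ there. Finally, $u\le\psi_{1+\gamma,\pi/4,b}$ for $b\ge e^{4/\varepsilon}$. Thus $T(\pi/4,b)\le1+\gamma$ for all large $b$, which proves the limit.

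*Strict inequality.* The convex function $b\mapsto T(1,b)$ is at most $2$ at $b=0$ and less than $2$ for large $b$. So it is less than $2$ for every $b>0$.

*The limit as $b/a\to0$.* Let $b\le a$, $u\in\mathcal U$ and $u\le\psi_{t,a,b}$. Put $s=\sqrt{2(a+b)/t}$. Since $t\ge a$, we have $s\le2$. Suppose that $s>1$. The subharmonic function $u+t\operatorname{Re}z^2$ is bounded above on the strip $s/2\le x\le s$. It is at most $b$ on the left boundary and at most $b+ts^2$ on the right boundary. Comparison with the linear interpolant at $z=1$ gives $t\le b+ts(2-s)$, that is, $t(s-1)^2\le b$. Hence
$$
\sqrt t\ge\sqrt{2(a+b)}-\sqrt b .
$$
This is trivially true if $s\le1$. Together with $T\le2a$ it proves the limit. ∎

**Proof of Theorem 4.1.** Both pilots satisfy $\mathbb E(\hat r_{ij}-\rho_{ij})^2\le C/n$. If $\rho_{ij}=0$, then $\hat r_{ij}$ is symmetrically distributed and
$$
\mathbb P\big(\sqrt n|\hat r_{ij}|\ge\sigma\sqrt{2\gamma L}\big)=n^{-\gamma+o(1)}\qquad\text{for }\gamma>0. \tag{7.7}
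$$
For Pearson's correlation this follows from $\hat r_{ij}^2\sim\mathrm{Beta}(\frac12,\frac{n-2}2)$. For Kendall's tau it follows from Jurczak (2014, Proposition 5.2). By monotonicity, (7.7) is uniform on compact sets of values $\gamma$.

Let $t$ be the threshold level. Under $\rho(B)$, the entries of $\hat B$ are the thresholded pilot values of the corresponding pairs of variables. We distinguish two cases.

*(i) $\sqrt n\,t\le(1-\delta)\sigma\sqrt{2a_n}$.* Take $B=0$, and let $\hat r_0$ be the pilot value of an uncorrelated pair. Bound $\|\hat B\|$ below by the length of one row. By (7.1) and (7.7), the risk is at least
$$
\frac{h^2d}{n}\,\mathbb P\big(|\hat r_0|\ge t+n^{-1/2}\big)\ge n^{-1-o(1)}\,pm\,e^{-(1-\delta)a_n}=n^{-1-o(1)}k^2e^{\delta a_n}.
$$
This exceeds $R_n=k^2n^{-1+o(1)}$ by a power of $n$.

*(ii) $\sqrt n\,t>(1-\delta)\sigma\sqrt{2a_n}$.* Put $\ell=(1-2\delta)\sigma\sqrt{2a_n}$. Let $\Theta$ be a circulant matrix whose nonzero entries in each row are
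$$
\min\big\{\ell,\,((1-\delta)\bar k/j)^{1/q}\big\},\qquad1\le j\le(1-\delta)\bar k ,
$$
all taken equal to $\ell$ if $q=0$. It is regular, and its row sums equal $(1-\delta+o(1))\bar k\ell^{1-q}/(1-q)$. Take $B=\Theta/\sqrt n$.

If $B_{ij}=0$, then $\mathbb E\hat B_{ij}=0$ by symmetry. Otherwise, by Chebyshev's inequality, the pilot exceeds $t$ in modulus with probability at most $C/L$. Its second moment is at most $CL/n$. The Cauchy–Schwarz inequality gives $|\mathbb E\hat B_{ij}|\le C/\sqrt n$. Therefore
$$
\big(\mathbb E\|\hat B-B\|^2\big)^{1/2}\ge\frac{\mathbf 1^T(B-\mathbb E\hat B)\mathbf 1}{d}\ge(1-\delta-o(1))\,\frac{\bar k\ell^{1-q}}{(1-q)\sqrt n}.
$$
Apply (7.1) and let $\delta\to0$. ∎

## References

Adamczak, R. and Wolff, P. (2015). Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. *Probab. Theory Related Fields* **162**, 531–586.

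Bandeira, A. S., Lucca, K., Nizić-Nikolac, P. and van Handel, R. (2024). Matrix chaos inequalities and chaos of combinatorial type. arXiv:2412.18468.

Bickel, P. and Levina, E. (2008). Covariance regularization by thresholding. *Ann. Statist.* **36**, 2577–2604.

Cai, T. and Liu, W. (2011). Adaptive thresholding for sparse covariance matrix estimation. *J. Amer. Statist. Assoc.* **106**, 672–684.

Cai, T. and Low, M. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.* **39**, 1012–1041.

Cai, T. and Wu, Y. (2020). Statistical and computational limits for sparse matrix detection. *Ann. Statist.* **48**, 1593–1614.

Cai, T. and Zhou, H. (2012). Optimal rates of convergence for sparse covariance matrix estimation. *Ann. Statist.* **40**, 2389–2420.

Chen, S. X., Qiu, Y. and Zhang, S. (2023). Sharp optimality for high-dimensional covariance testing under sparse signals. *Ann. Statist.* **51**, no. 5.

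Chikuse, Y. (1990). The matrix angular central Gaussian distribution. *J. Multivariate Anal.* **33**, 265–274.

Collier, O., Comminges, L. and Tsybakov, A. (2017). Minimax estimation of linear and quadratic functionals on sparsity classes. *Ann. Statist.* **45**, 923–958.

Deshpande, Y. and Montanari, A. (2016). Sparse PCA via covariance thresholding. *J. Mach. Learn. Res.* **17**.

Donoho, D. and Johnstone, I. (1994). Minimax risk over $\ell_p$-balls for $\ell_q$-error. *Probab. Theory Related Fields* **99**, 277–303.

El Karoui, N. (2008). Operator norm consistent estimation of large-dimensional sparse covariance matrices. *Ann. Statist.* **36**, 2717–2756.

Fan, Z. and Montanari, A. (2019). The spectral norm of random inner-product kernel matrices. *Probab. Theory Related Fields* **173**, 27–85.

Goes, J., Lerman, G. and Nadler, B. (2020). Robust sparse covariance estimation by thresholding Tyler's M-estimator. *Ann. Statist.* **48**, 86–110.

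Haagerup, U. and Pisier, G. (1993). Bounded linear operators between $C^*$-algebras. *Duke Math. J.* **71**, 889–925.

Hörmander, L. (1990). *An Introduction to Complex Analysis in Several Variables*, 3rd ed. North-Holland.

Juditsky, A. and Nemirovski, A. (2009). Nonparametric estimation by convex programming. *Ann. Statist.* **37**, 2278–2300.

Jurczak, K. (2014). The critical threshold level on Kendall's tau statistic concerning minimax estimation of sparse correlation matrices. arXiv:1408.3525.

Lepski, O. (1990). On a problem of adaptive estimation in Gaussian white noise. *Theory Probab. Appl.* **35**, 454–466.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* **113**, 221–253.

Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. In *Probability and Analysis*, Lecture Notes in Math. **1206**, 167–241. Springer.

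Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Ransford, T. (1995). *Potential Theory in the Complex Plane*. Cambridge University Press.

Rothman, A., Levina, E. and Zhu, J. (2009). Generalized thresholding of large covariance matrices. *J. Amer. Statist. Assoc.* **104**, 177–186.
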